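\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\smallskip}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\numberwithin{equation}{section}

\begin{document}
\title{Diffusion in the Supersymmetric Hyperbolic Sigma Model\\ in Three and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $\mathrm H^{2|2}$ sigma model in dimension $d\ge3$ at large inverse temperature $\beta$. We prove that $t_x-t_y$ obeys a Gaussian bound with variance $O(1/\beta)$ for all values of the Laplace parameter, uniformly in the volume and the regularization. The estimate $\langle\cosh^m(t_x-t_y)\rangle\le2$ of Disertori, Spencer and Zirnbauer is thereby extended from $m\le\beta^{1/8}$ to the optimal range $m\le \mathrm{const}\cdot\beta$. We then strengthen their quasi-diffusion to diffusion: the two-point function is bounded above and below by the free Green's function, both in momentum space and pointwise. The main tool is a Ward identity which, combined with Thomson's principle, gives a closed inequality for moments on any graph.
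\end{abstract}

\section{Introduction}

\subsection{History and motivation}

The $\mathrm H^{2|2}$ model was proposed by Zirnbauer \cite{Z} as a simplified field theory of the Anderson transition. It is localized at high temperature \cite{DS}. Its ordered phase in $d\ge3$ was established by Disertori, Spencer and Zirnbauer \cite{DSZ}, by an induction on length scales. Their main theorem says that for large $\beta$
\begin{equation}\label{old}
\av{\cosh^m(t_x-t_y)}\le2\qquad\text{if } m\le\beta^{1/8}.
\end{equation}
They deduced a bound on the field itself when $\ve|\Lambda|\ge|\Lambda|^{\alpha/3}$, with $\alpha\ge1/\ln\beta$. They also deduced a quasi-diffusive estimate for the two-point function. That estimate concerns non-negative test functions only, and its lower bound loses a power of the distance.

Sabot and Tarr\`es \cite{ST} identified the field $t$ with the environment of the vertex reinforced jump process (VRJP). Since then \eqref{old} and its variants have led to transience \cite{ST,DST,DMR1}, an invariance principle \cite{SZ}, and quenched Green's function asymptotics \cite{G}; see \cite{Sab} for a recent application. Hierarchical interactions are treated in \cite{DMR2}. With wired boundary conditions there is a unique transition point \cite{P}, and $\e^{t_x}$ is uniformly integrable above it \cite{R}. Berger, Legrand, Poudevigne and Sabot \cite{BLPS} proved that in $d\ge4$ all moments of $\e^{t_x}$ are bounded above the slab critical point. To our knowledge the following have remained open: the correct range of $m$ in \eqref{old}, boundedness of all moments at a fixed $\beta$ in $d=3$, and matching bounds for the two-point function. We settle these questions for large $\beta$.

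\subsection{The model in probabilistic form}

Take a finite connected graph with vertex set $V\cup\{\rho\}$ and edge weights $W_e>0$. All fields on $V$ are extended by $0$ to the root $\rho$. For $t\in\mathbb R^V$, an edge $e=(ij)$ carries the conductance $c_e=W_e\,\e^{t_i+t_j}$. Define the operator $D=D(t)$ on $\ell^2(V)$, whose scalar product is $[\,;\,]$, by
\[
[v;Dv]=\sum\nolimits_e c_e(\nabla_ev)^2,\qquad \nabla_ev=v_i-v_j,
\]
and put $g=D^{-1}$. The field $t$ has the density
\begin{equation}\label{dens}
p(t)=(2\pi)^{-|V|/2}\exp\Big(-\sum_eW_e(\cosh\nabla_et-1)-\sum_{i\in V}t_i\Big)\,\mathrm{Det}^{1/2}D .
\end{equation}
It has total mass one for every choice of weights \cite{DSZ,ST}. We write $\langle\cdot\rangle$ for the expectation and $\|\cdot\|_p$ for the corresponding $L^p$ norm.

The model of \cite{DSZ} is the case $V=\Lambda=(\mathbb Z/L\mathbb Z)^d$, $L\ge3$, with weight $\beta$ on nearest neighbor (NN) edges and weight $\ve>0$ on each edge $(i\rho)$. Its two-point function and the free Green's function are
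\[
C_{xy}=\av{\e^{t_x+t_y}g_{xy}},\qquad G_0=(-\beta\Delta+\ve)^{-1}.
\]
We let $|x-y|$ be the periodic $\ell^\infty$ distance, and abbreviate
\[
N=|\Lambda|,\quad z=\ve N,\quad \sigma=\Big(\frac1\beta+\frac1z\Big)^{1/2},\quad \xi=\sqrt{\beta/\ve},\quad \Gamma(r)=\frac{(1+r)^{2-d}}{\beta}+\frac1z .
\]
Constants $K$ depend only on $d$, and constants $K_p$ only on $d$ and $p$. Their values may change from line to line.

\subsection{Main results}

In the four theorems below $d\ge3$ and $\beta\ge\beta_0$, where $\beta_0\ge1$ depends only on $d$.

\begin{theorem}\label{t1}
For all $L$, $\ve>0$, $x,y\in\Lambda$ and all $\lambda\in\mathbb R$,
\begin{equation}\label{gauss}
\av{\e^{\lambda(t_x-t_y)}}\le \e^{K\lambda^2/\beta}.
\end{equation}
Consequently $\langle\cosh^m(t_x-t_y)\rangle\le2$ for $0\le m\le\beta/K$. This range is optimal up to the constant: if $x\ne y$, $\ve\le\beta$ and $m\ge2$, then $\langle\cosh^m(t_x-t_y)\rangle\ge \e^{m/(K\beta)}$.
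\end{theorem}

The next result shows that the field is bounded exactly when $\ve|\Lambda|$ stays away from zero.

\begin{theorem}\label{t2}
For all $L$, $\ve>0$ and $p\ge1$,
\[
2^{-p}(1+1/z)^p\le\av{\cosh^pt_x}\le K_p(1+1/z)^p .
\]
If $z\ge1$, then $\|\e^{\pm t_x}-1\|_p\le K_p\,\sigma$.
\end{theorem}

The last two theorems express diffusion.

\begin{theorem}\label{t3}
If $z\ge1$, then for every $f:\Lambda\to\mathbb R$, of arbitrary sign,
\[
(1+K\sigma)^{-1}[f;G_0f]\le[f;Cf]\le(1+K\sigma)\,[f;G_0f].
\]
\end{theorem}

In the thermodynamic limit the Fourier transform of $C$ is thus the diffusion pole $(\beta\omega(k)+\ve)^{-1}$, where $\omega(k)=\sum_i(2-2\cos k_i)$, up to a factor $1+O(\beta^{-1/2})$. The error is uniform in $k$ and $\ve$.

\begin{theorem}\label{t4}
If $z\ge1$ and $\ve\le\beta$, then for all $x,y\in\Lambda$, with $r=|x-y|$,
\[
K^{-1}\,\Gamma(r)\,\e^{-Kr/\xi}\le C_{xy}\le K\,\Gamma(r)\,\e^{-r/(K\xi)} .
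\]
\end{theorem}

\paragraph{Remark.} We do not reach the critical value of $\beta$. Whether such estimates, with $\beta$-dependent constants, hold in the whole ordered phase remains open. We also do not claim that the growth $\lambda^2$ in \eqref{gauss} is optimal for $|\lambda|\gg\beta$.

\subsection{Vertex reinforced jump process}

The first step of the proof uses no geometry and has explicit constants. Recall that the VRJP jumps from $i$ to $j$ at rate $W_{ij}(1+\ell_j)$, where $\ell_j$ is the time already spent at $j$.

\begin{corollary}\label{vrjp}
Consider an infinite, connected, locally finite graph with weights $W_e$. If the effective resistance from $x$ to infinity, for the conductances $W_e$, satisfies $\sup_xR_W(x,\infty)<1/3$, then the VRJP is almost surely transient.
\end{corollary}

On $\mathbb Z^3$ with $W\equiv\beta$ we have $R_W(0,\infty)=0.2527\ldots/\beta$, so $\beta\ge0.76$ suffices. The corollary also gives a transient phase on every transient vertex-transitive graph. Earlier results cover $\mathbb Z^d$ \cite{ST}, long-range jumps \cite{DMR1} and non-amenable graphs \cite{ACK}.

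\subsection{Outline of the paper}

Section \ref{s2} contains the Ward identities. The main one expresses moments of $\e^{t_y-t_x}$ through an effective resistance. By Thomson's principle this resistance is bounded by moments of the \emph{same} order, with a small prefactor. In Section \ref{s3} this gives moments of order up to $\mathrm{const}\cdot\beta$, without induction on scales. In Section \ref{s4} we repeat the argument in a tilted measure to control block averages, for which much higher moments are accessible. Theorems \ref{t1}--\ref{t4} are proved in Sections \ref{s5}--\ref{s8}.

\section{Ward identities and basic estimates}\label{s2}

\subsection{The identity due to rotations}

Here the graph is arbitrary. The following lemma is the rotational Ward identity $\langle L_0(\cdot)\rangle=0$ of \cite[Appendix B]{DSZ}, applied to the observable $s_xF(t)$. We give a proof without Grassmann variables.

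\begin{lemma}\label{ward}
Let $F(t)$ be $C^1$, with $F$ and its gradient of at most exponential growth. Then for $x\in V$,
\begin{equation}\label{W}
\av{(\e^{-2t_x}-1-3g_{xx})F}=-2\,\Big\langle\sum\nolimits_j g_{xj}\,\partial_{t_j}F\Big\rangle .
\end{equation}
\end{lemma}

\paragraph{Proof.} Put $h_j=g_{jj}$ and $\partial_j=\partial_{t_j}$. Sums over $k$ include the root. Since $Dg=\mathrm{Id}$,
\[
\partial_j\ln\mathrm{Det}\,D=\sum\nolimits_kc_{jk}(h_j+h_k-2g_{jk})=2-(Dh)_j .
\]
Moreover $W_{jk}\sinh(t_j-t_k)=\frac12c_{jk}(\e^{-2t_k}-\e^{-2t_j})$. Therefore
\[
\partial_j\ln p=\tfrac12\big(D(\e^{-2t}-1-h)\big)_j .
\]
From $\partial_jg=-g(\partial_jD)g$ we obtain, on collecting the two terms of each edge,
\[
\sum_j\partial_jg_{xj}=-\sum_{j,k}c_{jk}(g_{xj}-g_{xk})(g_{jj}-g_{kj})=-\sum_ec_e\,\nabla_eg_{x\cdot}\,\nabla_eh=-h_x .
\]
Hence $\sum_j\partial_j(g_{xj}\,p)=\frac12(\e^{-2t_x}-1-3h_x)\,p$. Multiply by $F$ and integrate by parts. There are no boundary terms, because $p$ decays doubly exponentially and $g$ grows at most exponentially. \qed

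For $x,y\in V\cup\{\rho\}$ let $u=g(\delta_x-\delta_y)$, where $\delta_\rho=0$. Then $R_{xy}=u_x-u_y$ is the effective resistance for the conductances $c_e$. The maximum principle gives $u_y\le0\le u_x$, so that $-R_{xy}\le u_y\le0$.

Put $X=\e^{t_y-t_x}$ and take $F=\e^{2t_y}X^{m-2}\e^{[f;t]}$, with $m\in\mathbb R$ and $f\in\mathbb R^V$. Subtract \eqref{W} at $y$ from \eqref{W} at $x$; at the root both sides of \eqref{W} vanish. Since $g_{xx}-g_{yy}=u_x+u_y$, the result is
\begin{equation}\label{W2}
\av{(X^m-X^{m-2})\e^{[f;t]}}=\av{X^{m-2}\e^{2t_y}\big((2m-1)R_{xy}+2u_y-2[f;u]\big)\e^{[f;t]}} .
\end{equation}

\subsection{Identities for the Schr\"odinger operator}

On the torus write $\psi_x=\e^{t_x}$ and $H=\psi^{-1}D\psi^{-1}$. The entries of $H$ are $-\beta$ on NN pairs and $b_x=D_{xx}/\psi_x^2$ on the diagonal. We have $H\psi=\ve\mathbf1$ and $C=\langle H^{-1}\rangle$, and the entries of $H^{-1}$ are positive.

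We quote the following from \cite{STZ,LW,SZ}. The vector $b$ has density
\[
(2\pi)^{-N/2}\,1_{H>0}\,\mathrm{Det}^{-1/2}H\;\exp\big(-\tfrac12[\mathbf1;H\mathbf1]-\tfrac12[\eta;H^{-1}\eta]+[\eta;\mathbf1]\big),\qquad\eta=\ve\mathbf1,
\]
and this expression has mass one for every $\eta\ge0$. Moreover $\langle b_x\rangle=2d\beta+\ve+1$, and the restrictions of $b$ to disjoint sets with no NN edge between them are independent. Replacing $\eta$ by $\eta+v$ yields
\begin{equation}\label{Lap}
\av{\exp\big(-[v;\psi]-\tfrac12[v;H^{-1}v]\big)}=\e^{-[v;\mathbf1]}\qquad\text{if all }v_x>-\ve .
\end{equation}
Differentiation at $v=0$ gives
\begin{equation}\label{cov}
\langle\psi_x\rangle=1,\qquad\av{(\psi_x-1)(\psi_y-1)}=C_{xy}.
\end{equation}
For $S\subset\Lambda$ take $v=-\frac\ve21_S$. Since $\ve H^{-1}1_S\le\psi$, we get
\begin{equation}\label{expS}
\Big\langle\exp\Big(\tfrac38\,\ve\sum\nolimits_{x\in S}\psi_x\Big)\Big\rangle\le\e^{\ve|S|/2}.
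\end{equation}

\subsection{Flows and lattice estimates}

A flow $\theta$ has divergence $f$ if $\sum_e\theta_e\nabla_ev=\sum_xf_xv_x$ for all $v$ vanishing at $\rho$. Thomson's principle states that then
\begin{equation}\label{Th}
[f;gf]\le\sum\nolimits_e|\theta_e|^2/c_e .
\end{equation}
As in \cite{DMR1}, we mostly use flows taken from the deterministic network. Next, let $u=g(\delta_x-\delta_y)$, and let $T$ be the truncation to an interval of length $h$. Then
\begin{equation}\label{trunc}
\sum\nolimits_ec_e(\nabla_eT(u))^2\le\sum\nolimits_ec_e\nabla_eu\,\nabla_eT(u)=T(u_x)-T(u_y)\le h .
\end{equation}

On the torus, $J[f]=\int_0^\infty\nabla\e^{s\Delta}f\,ds$ is a flow on NN edges whose divergence is $f$ minus its mean. We use the standard estimates, valid for $d\ge3$ uniformly in $L$ and $\ve$:
\begin{align}
&|J[\delta_x]_e|\le K(1+|e-x|)^{1-d}, && G_0(x,y)\le K\,\Gamma(|x-y|),\label{st1}\\
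&\sum_x|\nabla_e\e^{s\Delta}\delta_x|\le Ks^{-1/2}\e^{-s/(KL^2)}, &&\frac1N\sum_k\omega(k)\e^{-2s\omega(k)}\le Ks^{-1-d/2}.\label{st2}
\end{align}
The first bound shows that resistances in the torus with NN weights $\beta$ are at most $K/\beta$. We write $Y_e=\e^{-t_i-t_j}$ for $e=(ij)$, and $I_A=1_A/|A|$.

\section{Moments on an arbitrary graph}\label{s3}

\begin{proposition}\label{mom}
Let $y\in U\subset V\cup\{\rho\}$. Suppose that in the subgraph induced by $U$, with conductances $W_e$, every vertex has resistance at most $r$ to $y$. If $k\ge1$ and $(4k-1)r<1$, then
\[
\max_{x\in U}\av{\e^{2k(t_y-t_x)}}\le\prod_{j=1}^k\big(1-(4j-1)r\big)^{-1}.
\]
\end{proposition}

\paragraph{Proof.} Let $M_m=\max_{x\in U}\langle\e^{m(t_y-t_x)}\rangle$, which is finite. Choose a unit flow $\theta$ from $x$ to $y$ inside $U$ with $\sum\theta_e^2/W_e\le r$. By \eqref{Th},
\begin{equation}\label{Rb}
\e^{2t_y}R_{xy}\le\sum_{e=(ij)}\frac{\theta_e^2}{W_e}\,\e^{t_y-t_i}\,\e^{t_y-t_j}.
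\end{equation}
For $m\ge2$, H\"older's inequality gives $\langle X^{m-2}\e^{2t_y}R_{xy}\rangle\le rM_m$. So \eqref{W2} with $f=0$, together with $u_y\le0$, implies
\[
M_m\le M_{m-2}+(2m-1)\,r\,M_m .
\]
Since $M_0=1$, the claim follows. \qed

\paragraph{Proof of Corollary \ref{vrjp}.} Exhaust the graph by finite connected sets $V_n$, and contract the complement of $V_n$ to the root. By \cite[Theorem 1]{SZ}, the variables $\e^{t_x}$ of these models can be coupled so as to converge almost surely, and the VRJP is almost surely transient if the limit is almost surely positive. Contraction does not increase resistances. Proposition \ref{mom} with $y=\rho$ thus gives $\langle\e^{-2t_x}\rangle\le(1-3r)^{-1}$ for all $n$, where $r=\sup_xR_W(x,\infty)$. Fatou's lemma shows that the limit is positive. \qed

\section{Fluctuations of block averages}\label{s4}

From now on we work on the torus. The first lemma compares the field with its average over a cube. It rests on a variant of the NN bound \cite[Lemma 3]{DSZ}.

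\begin{lemma}\label{loc}
Let $B$ be a cube of side $\ell\le L$ with corner $x$. Then for $\lambda\in\mathbb R$,
\[
\ln\av{\e^{\lambda(t_x-[I_B;t])}}\le K\lambda^2/\beta+K|\lambda|\,\ell/\sqrt\beta .
\]
\end{lemma}

\paragraph{Proof.} Let $0\le\gamma_e\le\frac12$. If the NN weights are changed to $(1-\gamma_e)\beta$, the matrix tree theorem shows that $\mathrm{Det}\,D$ is multiplied by at least $\prod_e(1-\gamma_e)$. Both densities have mass one, so
\begin{equation}\label{NN}
\Big\langle\exp\sum\nolimits_e\beta\gamma_e(\cosh\nabla_et-1)\Big\rangle\le\prod\nolimits_e(1-\gamma_e)^{-1/2}\le\exp\sum\nolimits_e\gamma_e .
\end{equation}

Join $x$ to each point of $B$ by a monotone lattice path staying within distance $K$ of the straight segment. Let $\theta$ be the average of the corresponding unit flows. Then $t_x-[I_B;t]=\sum\theta_e\nabla_et$ and $|\theta_e|\le K(1+|e-x|)^{1-d}$. Hence $\sum\theta_e^2\le K$, and clearly $\sum|\theta_e|\le d\ell$. Choose $\gamma_e=\min(\frac12,|\lambda\theta_e|/\sqrt\beta)$. Whenever $\gamma_e>0$,
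\[
\lambda\theta_e\nabla_et\le\beta\gamma_e(\cosh\nabla_et-1)+\frac{\lambda^2\theta_e^2}{2\beta\gamma_e},\qquad
\frac{\lambda^2\theta_e^2}{2\beta\gamma_e}\le\frac{\lambda^2\theta_e^2}{\beta}+\frac{|\lambda\theta_e|}{2\sqrt\beta}.
\]
Sum over $e$ and apply \eqref{NN}. \qed

The next lemma is a deterministic estimate on $g$, proved by Stampacchia's truncation method. It involves only the inverse conductances, and it is homogeneous of degree one in them.

\begin{lemma}\label{pot}
Let $B,B'$ be cubes of side $\ell\le L$. There is a probability vector $\pi$ on NN edges, independent of $t$, such that for all $x,y\in\Lambda$
\[
\big|[I_B-I_{B'};g(\delta_x-\delta_y)]\big|\le K\beta^{-1}\ell^{2-d}\,\mathcal N,\qquad\mathcal N=\Big(\sum\nolimits_e\pi_eY_e^d\Big)^{1/d}.
\]
\end{lemma}

\paragraph{Proof.} Take $\pi_e$ proportional to $\ell^{-d}(1+\mathrm{dist}(e,B\cup B')/\ell)^{2-2d}$. The normalizing factor is of order one, since $2d-2>d$.

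Let $u=g(\delta_x-\delta_y)$. For $1\le j\le\ell^d$, let $A$ consist of $j$ points of $B$ where $u$ is largest, and $A'$ of $j$ points of $B'$ where $u$ is smallest. Put $h_j=\min_Au-\max_{A'}u$. Then
\[
[I_B-I_{B'};u]=\ell^{-d}\sum\nolimits_jh_j .
\]
Suppose $h_j>0$. Let $T$ be the truncation to $[\max_{A'}u,\min_Au]$, and let $\theta=J[I_A-I_{A'}]$. By Cauchy--Schwarz and \eqref{trunc},
\[
h_j=\sum\nolimits_e\theta_e\nabla_eT(u)\le\Big(\sum\nolimits_e\theta_e^2/c_e\Big)^{1/2}h_j^{1/2}.
\]
So in all cases \eqref{st1} gives
\[
h_j\le\frac K\beta\sum\nolimits_e\big(\varphi_A(e)^2+\varphi_{A'}(e)^2\big)Y_e,\qquad\varphi_A(e)=\frac1j\sum_{i\in A}(1+|e-i|)^{1-d}.
\]

We estimate the terms with $A$; those with $A'$ are treated alike. Edges at distance more than $\ell$ from $B$ have $\varphi_A(e)\le\mathrm{dist}(e,B)^{1-d}$. They contribute at most $K\ell^{2-d}\sum\pi_eY_e\le K\ell^{2-d}\mathcal N$ to $\sum\varphi_A^2Y_e$. On the remaining edges we have
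\[
\max\varphi_A\le Kj^{(1-d)/d},\qquad\sum\varphi_A\le K\ell,\qquad\Big(\sum Y_e^d\Big)^{1/d}\le K\ell\,\mathcal N.
\]
By H\"older's inequality their contribution is at most
\[
(\max\varphi_A)^{(d+1)/d}\Big(\sum\varphi_A\Big)^{(d-1)/d}K\ell\,\mathcal N\le K\,j^{-1+1/d^2}\,\ell^{2-1/d}\,\mathcal N .
\]
The average of this over $j\le\ell^d$ is at most $K\ell^{2-d}\mathcal N$. This proves the bound from above. Exchanging $x$ and $y$ gives the bound from below. \qed

\begin{lemma}\label{block}
There is $a_1=a_1(d)>0$ such that, for $\beta\ge\beta_0$ and cubes $B,B'$ of side $\ell\le L$,
\[
\av{\e^{p[I_B-I_{B'};t]}}\le\e^p\qquad\text{for }0\le p\le a_1\beta\ell^{d-2}.
\]
\end{lemma}

\paragraph{Proof.} Let $f=p(I_B-I_{B'})$, and let $\langle\cdot\rangle_f$ be the probability measure obtained by tilting with $\e^{[f;t]}$. Put
\[
M=\max_{x,y\in\Lambda}\av{\e^{2d(t_y-t_x)}}_f<\infty .
\]
We use \eqref{W2} with $m=2d$. In the tilted measure, $X^{m-2}$ has $L^{d/(d-1)}$ norm at most $M^{1-1/d}$, and $\e^{2t_y}\mathcal N$ has $L^d$ norm at most $M^{1/d}$. By \eqref{Rb}, $\e^{2t_y}R_{xy}$ has $L^d$ norm at most $K\beta^{-1}M^{1/d}$. With Lemma \ref{pot} we obtain
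\[
M\le M^{1-1/d}+K\beta^{-1}(1+p\,\ell^{2-d})\,M .
\]
Choose $\beta_0$ and $a_1$ so that the last coefficient is at most $\frac12$. Then $M\le2^d$, and Jensen's inequality gives $\langle t_y-t_x\rangle_f\le1$ for all $x,y$. Hence the $p$-derivative of $\ln\langle\e^{p[I_B-I_{B'};t]}\rangle$ is at most $1$ throughout the stated range. \qed

\section{Proof of Theorem \ref{t1}}\label{s5}

Put $\tau=t_x-t_y$. The reflection of the torus that exchanges $x$ and $y$ shows that $\tau$ is symmetric. So we may assume $\lambda\ge0$.

\paragraph{Case 1: $\lambda\le a_0\beta$.} Apply Proposition \ref{mom} with $U=\Lambda$ and $r\le K/\beta$. If $a_0=a_0(d)$ is small and $\beta_0$ is large, we get $\langle\e^{2k\tau}\rangle\le\e^{Kk^2/\beta}$ for integers $1\le k\le a_0\beta/2+1$. By Jensen's inequality this gives \eqref{gauss} for $2\le\lambda\le a_0\beta$. For $\lambda\le2$, use symmetry and $\cosh\lambda\tau-1\le\frac14\lambda^2(\cosh2\tau-1)$.

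\paragraph{Case 2: $\lambda>a_0\beta$.} Let $\ell$ be the smaller of $L$ and $\lceil(3\lambda/(a_1\beta))^{1/(d-2)}\rceil$. Then $\ell\le K\lambda/\beta$. Take cubes $B,B'$ of side $\ell$ with corners $x,y$, and write
\[
\tau=(t_x-[I_B;t])+[I_B-I_{B'};t]+([I_{B'};t]-t_y).
\]
The middle term vanishes if $\ell=L$. Otherwise Lemma \ref{block} applies to it with $p=3\lambda$. Lemma \ref{loc} applies to the other two terms. H\"older's inequality now gives
\[
\ln\langle\e^{\lambda\tau}\rangle\le\lambda+K\lambda^2/\beta+K\lambda\ell/\sqrt\beta\le K\lambda^2/\beta .
\]
This proves \eqref{gauss}.

\paragraph{Powers of $\cosh$.} Let $\zeta$ be an independent standard normal variable. Since $\cosh^m\tau\le\e^{m\tau^2/2}=\mathbb E_\zeta\,\e^{\sqrt m\,\zeta\tau}$, the bound \eqref{gauss} yields $\langle\cosh^m\tau\rangle\le(1-2Km/\beta)^{-1/2}$. This is at most $2$ for $m\le3\beta/(8K)$.

For the converse, note that $R_{xy}\ge1/D_{yy}$ when $x\ne y$. Then \eqref{W2} with $m=2$, $f=0$ and $u_y\ge-R_{xy}$ gives
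\[
2\langle\cosh^2\tau\rangle-2=\langle X^2\rangle-1\ge\langle\e^{2t_y}R_{xy}\rangle\ge\langle b_y^{-1}\rangle\ge(2d\beta+\ve+1)^{-1}.
\]
For $m\ge2$ we conclude by $\langle\cosh^m\tau\rangle\ge\langle\cosh^2\tau\rangle^{m/2}$. \qed

\section{Proof of Theorem \ref{t2}}\label{s6}

Let $\Psi=N^{-1}\sum_x\psi_x$. Taking $v=(\tau-1)\ve\mathbf1$ in \eqref{Lap}, with a number $\tau\ge1$, we find
\begin{equation}\label{IG}
\langle w_\tau\rangle=\e^{-z(\tau-1)},\qquad w_\tau:=\e^{-z(\tau^2-1)\Psi/2}.
\end{equation}
So $\Psi$ is inverse Gaussian with mean $1$ and shape parameter $z$. In particular $z(\Psi^{1/2}-\Psi^{-1/2})^2$ is distributed as the square of a standard normal variable. It follows that $\langle\Psi^{-1}\rangle=1+1/z$ and $\|\Psi^{\pm1}\|_p\le K_p(1+1/z)$. For $z\ge1$ it also follows that $\|\Psi^{\pm1}-1\|_p\le K_pz^{-1/2}$.

Now write $\psi_x=\Psi/A_x$, where $A_x=N^{-1}\sum_y\e^{t_y-t_x}$. By Theorem \ref{t1} and convexity, $\|A_x^{\pm1}\|_p\le K_p$ and $\|A_x-1\|_p\le K_p\beta^{-1/2}$. Both upper bounds follow by H\"older's inequality. For the lower bound, translation invariance and Jensen's inequality give
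\[
\langle\e^{-pt_x}\rangle\ge\langle\Psi^{-p}\rangle\ge(1+1/z)^p .
\]
\qed

\section{Proof of Theorem \ref{t3}}\label{s7}

By translation invariance it suffices to bound the eigenvalues $\hat C(k)$ of $C$. We have $\hat C(0)=1/\ve$, because $\ve H^{-1}\mathbf1=\psi$. Fix $k\ne0$, and put $f_x=\e^{ik\cdot x}$ and $\omega=\omega(k)$. Scalar products are now Hermitian. Then
\[
N\hat C(k)=\langle Q\rangle,\qquad Q=[f\psi;g\,f\psi].
\]
Note that $\sigma\le\sqrt2$.

\subsection{Lower bound}

For every real $a$ we have $Q\ge2a[f;f\psi]-a^2[f;Df]$. By \eqref{cov} and Theorem \ref{t2}, $\langle\psi_x\rangle=1$ and $\langle\psi_i\psi_j\rangle\le1+K\sigma^2$. Averaging gives
\[
\hat C(k)\ge2a-a^2(1+K\sigma^2)(\beta\omega+\ve),
\]
and it remains to optimize in $a$. \qed

\subsection{Upper bound}

We first separate the zero mode. Let $Z=\sum_xf_x\psi_x$ and $\phi=Z/(N\Psi)$. Then $|\phi|\le1$, and $(f-\phi)\psi$ has sum zero. Since $g\psi=\ve^{-1}\mathbf1$,
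\begin{equation}\label{split}
Q=\cL+\frac{|Z|^2}{z\Psi},\qquad\cL=[(f-\phi)\psi;g\,(f-\phi)\psi].
\end{equation}

\begin{lemma}\label{zero}
$\av{|Z|^2/\Psi}\le\av{\cL/\Psi}$.
\end{lemma}

\paragraph{Proof.} In \eqref{Lap} take $v=(\tau-1)\ve\mathbf1+a\,\mathrm{Re}f$, and differentiate twice at $a=0$. Do the same with $\mathrm{Im}f$ and add the results. This gives $\tau^2\langle w_\tau|Z|^2\rangle=\langle w_\tau Q\rangle$.

Put $\Phi(\tau)=\langle w_\tau|Z|^2/\Psi\rangle$, so that $\Phi'=-z\tau\langle w_\tau|Z|^2\rangle$. By \eqref{split} the identity above reads $(\tau\Phi)'=-z\langle w_\tau\cL\rangle$. Also $\tau\Phi\to0$ as $\tau\to\infty$, by $|Z|\le N\Psi$ and \eqref{IG}. Using $w_\tau\le\e^{-z(\tau-1)\Psi}$ we get
\[
\Phi(1)=z\int_1^\infty\langle w_\tau\cL\rangle\,d\tau\le\av{\cL/\Psi}.
\]
\qed

Let $\chi=\psi-1$. The flow
\[
\theta=J[f]+J[f\chi]-\phi\,J[\chi]
\]
has divergence $(f-\phi)\psi$, so $\cL\le\beta^{-1}\sum_e|\theta_e|^2Y_e$. Its first term is deterministic, with $|J[f]_e|\le\omega^{-1/2}$ and $\sum_e|J[f]_e|^2=N/\omega$. We control the other terms by the finite number
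\[
A=\max_{q\ne0}\beta\,\omega(q)\hat C(q),
\]
which will then be shown to be bounded.

\begin{lemma}\label{flow}
For every NN edge $e$, $\|\theta_e-J[f]_e\|_{16/7}\le K\sigma\,\omega^{-1/2}(1+A)^{3/8}$.
\end{lemma}

\paragraph{Proof.} Let $F_s=\nabla_e\e^{s\Delta}(f\chi)$. By \eqref{st2} and Theorem \ref{t2}, $\|F_s\|_4\le K\sigma s^{-1/2}$. So the times $s\le1/\omega$ contribute at most $K\sigma\omega^{-1/2}$ to $\|J[f\chi]_e\|_{16/7}$.

Now let $s=\tau/\omega$ with $\tau\ge1$. By \eqref{cov},
\[
\|F_s\|_2^2\le\frac1N\sum\nolimits_q\hat C(q)\,\omega(q+k)\,\e^{-2s\omega(q+k)}.
\]
If $\omega(q)\ge\omega/4$, then $\hat C(q)\le4A/(\beta\omega)$. By \eqref{st2} these terms sum to at most $KA\beta^{-1}\omega^{d/2}\tau^{-1-d/2}$. For the other $q$, subadditivity of $\sqrt{\omega(\cdot)}$ gives $\omega/4\le\omega(q+k)\le9\omega/4$. Since $N^{-1}\sum_q\hat C(q)=\langle\chi_x^2\rangle\le K\sigma^2$, they sum to at most $K\sigma^2\omega\,\e^{-\tau/2}$. As $d\ge3$ and $\omega\le4d$, we conclude that
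\[
\|F_s\|_2\le K\sigma\sqrt\omega\,(1+A)^{1/2}\tau^{-5/4}.
\]
Interpolation gives
\[
\|F_s\|_{16/7}\le\|F_s\|_2^{3/4}\|F_s\|_4^{1/4}\le K\sigma\sqrt\omega\,(1+A)^{3/8}\tau^{-17/16}.
\]
Integrating over $ds=d\tau/\omega$ proves the required bound for $J[f\chi]$.

For the last term, \eqref{st2} gives $\|J[\chi]_e\|_{32}\le K\sigma L$. Moreover $|\phi|\le|\phi|^{3/4}=|Z/N|^{3/4}\Psi^{-3/4}$, and $\langle|Z/N|^2\rangle=\hat C(k)/N\le A/(\omega N)$. H\"older's inequality with $\frac7{16}=\frac38+\frac1{32}+\frac1{32}$ yields
\[
\|\phi\,J[\chi]_e\|_{16/7}\le K\sigma A^{3/8}\omega^{-3/8}L^{1-3d/8}\le K\sigma A^{3/8}\omega^{-1/2}.
\]
\qed

By \eqref{split}, Lemmas \ref{zero} and \ref{flow}, and H\"older's inequality with $\frac78+\frac18=1$,
\[
\beta\omega\,\hat C(k)\le\frac\omega N\sum\nolimits_e\Big\langle|\theta_e|^2\,Y_e\Big(1+\frac1{z\Psi}\Big)\Big\rangle\le K(1+A)^{3/4}.
\]
Taking the maximum over $k$ shows that $A\le K$. We insert this in Lemma \ref{flow} and use $\|Y_e-1\|_8\le K\sigma$. The result is
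\begin{equation}\label{two}
\frac1N\sum\nolimits_e\av{|\theta_e|^2Y_e}\le\frac{1+K\sigma}\omega,\qquad\frac1N\av{|Z|^2/\Psi}\le\frac K{\beta\omega}.
\end{equation}

Finally let $\alpha=\beta\omega/(\beta\omega+\ve)$. Consider the flow which equals $\alpha\theta$ on NN edges and $\psi_x(\alpha\phi+(1-\alpha)f_x)$ on the edge $(x\rho)$. It has divergence $f\psi$. Its energy on the root edges is
\[
\alpha(2-\alpha)\frac{|Z|^2}{z\Psi}+(1-\alpha)^2\frac{N\Psi}\ve .
\]
By \eqref{Th}, \eqref{two} and $1/z\le\sigma^2$,
\[
\hat C(k)\le\frac{\alpha^2(1+K\sigma)}{\beta\omega}+\frac{(1-\alpha)^2}\ve+\frac{2\alpha K}{z\beta\omega}\le\frac{1+K\sigma}{\beta\omega+\ve}.
\]
\qed

\section{Proof of Theorem \ref{t4}}\label{s8}

Here $z\ge1$ and $\xi\ge1$. By Theorem \ref{t2}, all moments of $\psi_x^{\pm1}$ are bounded.

\subsection{Local estimates}

We quote two deterministic results on $\mathbb Z^{d+1}$ with positive conductances $c$. Let $q=2(d+1)$. For a region $B$, let $\Theta(B)$ be the larger of $1$ and the product of the normalized $\ell^q$ norms of $c$ and $1/c$ over the edges meeting $B$.

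\begin{enumerate}
\item[(i)] \cite[Theorem 1.3]{ADS} Let $U>0$ be harmonic on a ball $B$ of the graph metric. On the concentric ball of half the radius, $\max U\le\exp(K\Theta(B)^K)\min U$.
\item[(ii)] \cite[Theorem 2]{BS} Let $U$ be harmonic on $\mathbb Z^{d+1}$, and let $B$ be a cube of radius $2n$. The maximum of $|U|$ on the concentric cube of radius $n$ is at most $K\Theta(B)^K$ times the average of $|U|$ on $B$.
\end{enumerate}

In (ii) it suffices that $U$ be harmonic in the interior of $B$. Indeed, each boundary point of a cube has an outside neighbor adjacent to no other point of the cube. So $U$ can be extended harmonically, one layer at a time.

Let $\kappa=2(d+1)$ and $B(w,n)=\{i\in\Lambda:|i-w|\le n\}$.

\begin{lemma}\label{har}
For $w\in\Lambda$ and an integer $1\le n\le\xi$ there is a random variable $\cY_w\ge1$, with $\|\cY_w\|_p\le K_p$ for all $p$, having the following property. If $u\ge0$ and $Du=0$ on $B(w,\kappa n)$, then
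\begin{enumerate}
\item[(a)] $\max_{B(w,n)}u\le\cY_w\,[I_{B(w,2n)};u]$;
\item[(b)] $\max_{B(w,n)}u\le\e^{\cY_w}\min_{B(w,n)}u$;
\item[(c)] if moreover $u\le1$ and $n\ge\xi/2$, then $\max_{B(w,n)}u\le1-\e^{-\cY_w}$.
\end{enumerate}
\end{lemma}

\paragraph{Proof.} We may assume $B(w,\kappa n)\ne\Lambda$, since otherwise $u=0$. Lift $u$ and $\psi$ to $\mathbb Z^d$. We remove the mass term by the classical device of adding a coordinate.

Put $\mu=1/((\kappa+1)\xi)$ and $a=\xi^{-2}/(2-2\cos\mu)$, so that $1\le a\le K$. On $\mathbb Z^d\times\mathbb Z$, give horizontal edges the conductance $\psi_i\psi_j$, and vertical edges above $i$ the conductance $a\psi_i$. Then $U(i,h)=u_i\cos\mu h$ is harmonic at all points with $i\in B(w,\kappa n)$. It is non-negative for $|h|\le\kappa n+1$. The quantities $\Theta$ have bounded moments of all orders.

Now (ii) gives (a), and (i) gives (b). (Zeros are harmless, as we may add a small constant to $U$.) For (c) apply (i) to $1-U$, comparing the points $(i,0)$ and $(i,n)$. At the second point $1-U\ge1-\cos\mu n\ge1/K$. \qed

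\subsection{Upper bound}

\paragraph{Step 1: distances of order at most $\xi$.} Let $I=I_{B(w,n)}$ with $0\le n\le L$. In \eqref{Th} use the minimizing flow for the conductances $\beta,\ve$. Minkowski's inequality and \eqref{st1} give
\[
\|[I;gI]\|_p\le K_p[I;G_0I]\le K_p\Gamma(n).
\]
Suppose $1\le n\le\xi$ and $|x-y|>(\kappa+2)n$. Apply Lemma \ref{har}(a) in each variable of $g$, and then the Cauchy--Schwarz inequality for the form $g$. This gives
\begin{equation}\label{gmax}
\big\|\max\nolimits_{i\in B(x,n)}g_{iy}\big\|_p\le K_p\Gamma(n).
\end{equation}
For $r\ge\kappa+3$ choose $n=\lfloor\min(r/(\kappa+3),\xi)\rfloor$. For smaller $r$ use $g_{xy}\le g_{yy}$. In both cases
\begin{equation}\label{gp}
\|g_{xy}\|_p\le K_p\,\Gamma(\min(r,\xi)).
\end{equation}
This proves the upper bound for $r\le K_1\xi$, for any fixed $K_1$.

\paragraph{Step 2: reduction to a survival probability.} Let $r>K_1\xi$ with $K_1$ large, and put $n=\lfloor\xi\rfloor$. Consider the random walk with conductances $c_e$, killed on reaching $\rho$. Let $\Pi$ be the probability, given $t$, that the walk from $x$ reaches distance $r/2$ from $x$.

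Let $S$ be the maximum of $g_{iy}$ over the sphere $|i-y|=(\kappa+3)n$. Stopping the walk on this sphere gives $g_{xy}\le S\,\Pi$. Also $\|S\|_p\le K_p\Gamma(n)$, by \eqref{gmax} and a covering of the sphere by $K$ cubes. Hence $C_{xy}\le K\Gamma(n)\langle\Pi\rangle^{1/2}$. Since $\Gamma(n)\le K(r/\xi)^{d-2}\Gamma(r)$, it remains to prove
\begin{equation}\label{Pi}
\langle\Pi\rangle\le K\e^{-r/(K\xi)}.
\end{equation}

\paragraph{Step 3: killing in one cube.} Let $B=B(w,n)$ and $B^+=B(w,\kappa n)$. Let $k_i$ be the probability that the walk from $i$ is killed before leaving $B^+$, with $k=0$ outside $B^+$. Then $D(1-k)=0$ on $B^+$, so $k\ge\e^{-\cY_w}$ on $B$ by Lemma \ref{har}(c).

The variables $\cY_w$ of different cubes are dependent, and we replace them by local ones. On $B^+$ we have $\psi k=\ve H_+^{-1}\mathbf1$, where $H_+$ is the restriction of $H$ to $B^+$. Define
\[
Z_w=\sup\frac{v_i}{(1+[I_B;v])\,(\ve H_+^{-1}\mathbf1)_i},
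\]
where the supremum is over $i\in B$ and over all $v:\Lambda\to(0,\infty)$ with $Hv=\ve$ on $B^+$. This is a function of $(b_i)_{i\in B^+}$ alone. The choice $v=\psi$ shows that
\begin{equation}\label{kill}
\min\nolimits_Bk\ge Z_w^{-1}(1+[I_B;\psi])^{-1}.
\end{equation}

For any admissible $v$, the function $u=v/\psi-k$ satisfies $Du=0$ on $B^+$ and is positive outside. So $u\ge0$, and Lemma \ref{har}(b) gives $u_i\le\e^{\cY_w}[I_B;v]/[I_B;\psi]$ on $B$. Since $v_i/(\psi_ik_i)=1+u_i/k_i$, we obtain
\[
Z_w\le1+\e^{2\cY_w}/[I_B;\psi].
\]
Hence $\mathrm{Prob}(Z_w>M)\le\delta(M)$, where $\delta(M)\to0$ as $M\to\infty$, uniformly in all parameters.

\paragraph{Step 4: counting good cubes.} Tile a neighborhood of $B(x,r/2)$ by the cubes $B(w,n)$ with $w\in x+(2n+1)\mathbb Z^d$. For large $K_1$ these cubes and their enlargements do not wrap around the torus. Call a cube $B$ good if $Z_w\le M$ and $[I_B;\psi]\le M$, where $M\ge6$.

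Fix a family of $\ell=\lfloor r/(6n)\rfloor$ cubes. By the independence property of $b$, the probability that a quarter of them have $Z_w>M$ is at most $2^\ell\delta(M)^{\ell/K}$. By \eqref{expS} and $\ve(2n+1)^d\ge\ve\xi^2\ge1$, the probability that a quarter of them have $[I_B;\psi]>M$ is at most $\e^{\ell(1/2-3M/32)}$.

There are at most $K^\ell$ connected families of $\ell$ cubes containing the cube of $x$. Fix $M=M(d)$ large. Then, with probability at least $1-\e^{-\ell}$, every such family contains $\ell/2$ good cubes. On this event every lattice path from $x$ to distance $r/2$ meets at least $\ell/2$ good cubes.

By \eqref{kill}, a walk in a good cube is killed before leaving its enlargement with probability at least $1/(M+M^2)$. Each enlargement meets at most $K$ cubes. So a walk that reaches distance $r/2$ must survive at least $\ell/K-1$ successive such trials. The strong Markov property gives $\Pi\le K\e^{-\ell/K}$ on the event above, and \eqref{Pi} follows. \qed

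\subsection{Lower bound}

Let $u=g\delta_y$, and note that $\ve\sum_i\psi_iu_i=1$. We shall find an event $E$ of probability at least $\frac12$, and a variable $\Xi\ge0$ with $\langle\Xi\rangle\le K(1+r/\xi)$, such that
\begin{equation}\label{goal}
\psi_x\psi_yu_x\ge\Gamma(r)\,\e^{-\Xi}\qquad\text{on }E.
\end{equation}
This suffices, because $\Xi\le4\langle\Xi\rangle$ with probability at least $\frac34$. Let $n=\lfloor\delta\min(r,\xi)\rfloor$, where $\delta=\delta(d)$ is a small constant chosen below.

\paragraph{Case 1: $n\le\kappa$.} Here $r\le K(1+r/\xi)$. Since $u$ is maximal at $y$, we have $u_y\ge1/(z\Psi)$. We also have $u_y\ge1/D_{yy}$. For neighbors $i,j$ we have $u_i\ge(c_{ij}/D_{ii})u_j$, and $\langle\ln(D_{ii}/c_{ij})\rangle\le K$ because $\ve\le\beta$. Following a shortest path from $y$ to $x$ gives \eqref{goal}, with $E$ the whole space.

\paragraph{Case 2: $n>\kappa$.} Put $P=\ve\sum_{i\in B(y,2n)}\psi_iu_i$. By \eqref{gp},
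\[
\langle P\rangle\le K(n^2/\xi^2+n^d/N)\le K\delta^2 .
\]
Fix $\delta$ so that $E=\{P\le\frac12\}$ has probability at least $\frac12$. Let $S$ be the maximum of $u$ on the sphere $|i-y|=n$. By the maximum principle, $u_i\le S$ whenever $|i-y|\ge n$. In particular $1\le P+Sz\Psi$, so $S\ge1/(2z\Psi)$ on $E$.

Take a cutoff $0\le\eta\le1$ which equals $1$ on $B(y,n)$, is supported in $B(y,2n)$, and has $|\nabla\eta|\le1/n$ on NN edges. Let $\mathcal E=\sum_{\rm NN}c_e(\nabla_e\eta)^2$, so that $\langle\mathcal E\rangle\le K\beta n^{d-2}$. On the NN edges where $\nabla\eta\ne0$ we have $\nabla u=\nabla\min(u,S)$. Therefore \eqref{trunc} gives
\[
1=[\eta;Du]\le\mathcal E^{1/2}S^{1/2}+P ,
\]
and $S\ge1/(4\mathcal E)$ on $E$. Combining the two lower bounds, we have on $E$
\[
S\ge\Gamma(n)/\cY',\qquad\cY'=K\big(1+\Psi+\mathcal E\beta^{-1}n^{2-d}\big),\qquad\langle\cY'\rangle\le K .
\]

Let $n'=\lfloor n/(\kappa+1)\rfloor\ge1$. Cover the sphere, together with a shortest path from it to $x$, by a connected system of overlapping cubes $B(w,n')$ with $|w-y|\ge n$. At most $K(1+r/\xi)$ cubes are needed, and Lemma \ref{har}(b) applies to $u$ in each of them. Thus $u_x\ge S\exp(-\sum_w\cY_w)$. Since $\Gamma(n)\ge\Gamma(r)$, we obtain \eqref{goal} with
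\[
\Xi=|t_x|+|t_y|+\ln\cY'+\sum\nolimits_w\cY_w .
\]
This completes the proof of Theorem \ref{t4}. \qed

\end{document}
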